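# GCH with no Souslin trees on successors of uncountable regular cardinals

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Relative to a huge cardinal, GCH is consistent with "for every regular uncountable $\mu$, all $\mu^+$-Aronszajn trees are special". So the non-reflection hypothesis cannot be dropped from the Kojman–Shelah theorem, even if one asks only for a Souslin tree, complete or not, on some such $\mu^+$.

**Introduction.** Kojman and Shelah [KS], improving on Gregory [G], obtained a $\mu$-complete Souslin tree on $\mu^+$ from $\mu^{<\mu}=\mu$, $2^\mu=\mu^+$ and a non-reflecting stationary set of ordinals of cofinality $<\mu$. They asked whether GCH alone suffices. Rinot [R3] weakened the third hypothesis to the existence of a $\square(\mu^+,\mu)$-sequence that has width $<\mu$ at stationarily many points of cofinality $<\mu$.

In the other direction, Jensen [DJ] obtained GCH with no $\aleph_1$-Souslin tree, and Laver and Shelah [LS] obtained CH with no $\aleph_2$-Souslin tree. Golshani and Hayut [GH] specialized the Aronszajn trees on all successors of regulars, without GCH. A preprint of Asperó and Golshani [AG] gives, from a weakly compact cardinal, GCH with all $\aleph_2$-Aronszajn trees special, and notes that $\aleph_2$ may be replaced by any one successor of a regular. This leaves open whether GCH gives a Souslin tree on $\mu^+$ for *some* regular uncountable $\mu$. Whether it gives one on at least one of $\mu^+,\mu^{++}$ is a question recorded in [R1].

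We answer both negatively (Corollary 5). Theorem 2 specializes the trees on one cardinal, in a form that can be repeated at the next cardinal. Theorem 3 supplies the chain condition it needs, and Theorem 4 treats $\omega$ consecutive cardinals.

Iterating Souslin trees with the help of fast clubs is Jensen's method [DJ]. The separation argument in 3.6 descends from [LS], and the idea of anticipating a forcing with a small chain condition is from [GH]. Nothing from [AG] is used.

**1. Notation.**

(1) Stronger conditions are smaller, and equivalent conditions are identified. A poset is *$\mu$-closed (with infima)* if decreasing sequences of length $<\mu$ have (greatest) lower bounds. A $\mu^+$-tree is *special* if it is a union of $\mu$ antichains.

(2) $\kappa\to\lambda$ means that there is an elementary $j:V\to M$ with critical point $\kappa$, $j(\kappa)=\lambda$ and ${}^{<\lambda}M\subseteq M$. This is preserved by forcing of size $<\kappa$.

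(3) Let $\mu$ be regular and $\kappa>\mu$ inaccessible. A *$(\mu,\kappa)$-collapse* is an iteration $\mathbb L$ of length $\kappa$, with supports of size $<\mu$, that forces $\kappa=\mu^+$. Its iterands must have size $<\kappa$ and be $\mu$-closed with infima, and unboundedly many of them, the *Cohen steps*, must be ${}^{<\mu}\mu$. Such an iteration is $\kappa$-c.c. We write $W_\eta$ for the extension by $\mathbb L_\eta$.

(4) Let $\eta$ be a Cohen step and let $Q\in W_\eta$ be $\mu$-closed with infima. A *reading of $Q$ at $\eta$* is a triple $r=(\eta,e,q)$, where $e\in W_\eta$ maps $\mu$ onto $Q$ and $q\in Q$ is the *start*. Define $r(\sigma)$ for $\sigma\in{}^{<\mu}\mu$ as follows:

- $r(\emptyset)=q$, and infima are taken at limits;
- $r(\sigma^\frown i)=e(i)$ if $e(i)\le r(\sigma)$, and $r(\sigma^\frown i)=r(\sigma)$ otherwise.

The values along the Cohen function added at $\eta$ generate a $W_\eta$-generic filter on $Q$.

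Suppose $r$ is given by an $\mathbb L_\eta$-name. For $c\in\mathbb L$ let $r[c]$ name $r(c(\eta))$. Then $c$ forces $r[c]$ into the filter, and $c\mapsto r[c]$ respects infima. To *push* an $\mathbb L_\eta$-name $\dot q$ is to append to $c(\eta)$ the least index of $\dot q$, if it has one. The new value is $\dot q$ whenever $\dot q\le r[c]$.

(5) We use two standard facts about a regular $\kappa$.

- *Easton's lemma.* If $P$ is $\kappa$-c.c. and $Q$ is $\kappa$-closed, then $P$ is $\kappa$-c.c. in $V^Q$, and $Q$ adds no sequences of length $<\kappa$ to $V^P$.
- *Kurepa's lemma* ([K], 7.9). If $\mu<\kappa$, a tree of height $\kappa$ with levels of size $<\mu$ has a cofinal branch.

**2. Theorem.** Suppose that

(a) $\mu$ is regular and uncountable, and $\mu<\kappa\to\lambda$;

(b) $W=V[G]$ is an extension by a $(\mu,\kappa)$-collapse $\mathbb L$;

(c) in $W$, $\mathbb B$ is a complete $\mu$-c.c. Boolean algebra of size $\le\kappa$.

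*Then* there are a $(\kappa,\lambda)$-collapse $\mathbb F\in W$ and, in $W^{\mathbb F}$, a $\mu$-closed $\kappa$-c.c. poset $\mathbb T$ of size $\lambda$ which adds no $\mu$-sequences, such that $\mathbb T\times\mathbb B$ forces all $\kappa$-Aronszajn trees to be special.

**Discussion.** The forcing $\mathbb F$ adds a system of $\kappa$-c.c. trees, and $\mathbb T$ adds a branch through each. In Theorem 4, $\mathbb F$ will serve as $\mathbb L$ for the next cardinal, and $\mathbb T\times\mathbb B$ will give the next $\mathbb B$.

The difficulty is that at stages of cofinality $<\mu$ we take full inverse limits, and these must remain $\kappa$-c.c. To secure this, the levels of cofinality $\mu$ are read from Cohen steps of $\mathbb L$. Fast clubs make later trees use much later steps.

**Proof.** Work in $W$, where $\mu^{<\mu}=\mu$ and $2^\mu=\mu^+=\kappa$. For $\xi<\lambda$ let $F_\xi$ be the iteration up to and including stage $\xi$, with generic $g_\xi$. In $W[g_\xi]$ we define:

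- a continuous increasing sequence $\langle a^\xi_\alpha:\alpha<\kappa\rangle$ of sets of size $\le\mu$ with union $\xi$;
- an unbounded $D_\xi\subseteq\kappa$, consisting of limit ordinals of cofinality $<\mu$ and closed under suprema of fewer than $\mu$ elements;
- a tree $T^\xi$, ordered by inclusion, whose level $T^\xi_\alpha$ consists of functions $a^\xi_\alpha\times\alpha\to{}^\mu\mu$.

For a node $x$, write $x|\zeta$ for its restriction to the rows below $\zeta$, and $x{\restriction}\alpha$ for its restriction to $a^\xi_\alpha\times\alpha$. We demand:

(i) Each level is nonempty, has size $\le\mu$, and is the set of restrictions of any higher level.

(ii) The union of a chain of fewer than $\mu$ nodes with levels in $D_\xi$ is a node.

(iii) If $\beta\in D_\xi$ and $\zeta\in a^\xi_\beta$, then $\beta\in D_\zeta$ and $a^\zeta_\beta=a^\xi_\beta\cap\zeta$.

(iv) For such $\beta,\zeta$, every $y\in T^\xi_\beta$ has $y|\zeta\in T^\zeta_\beta$. Conversely, if $\alpha\in(D_\xi\cap\beta)\cup\{0\}$, $x\in T^\xi_\alpha$ and $x|\zeta\subseteq t\in T^\zeta_\beta$, then $x\cup t$ extends to a node of $T^\xi_\beta$.

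(v) $T^\xi$ is $\kappa$-c.c.

Demand (v) is left to Theorem 3. It persists to later stages by Easton's lemma. It implies that each dense open set contains a whole level. Hence $T^\xi$ adds no $\mu$-sequences and all its cofinal branches are generic. We identify a branch with its union. By (iv), a generic branch $b$ of $T^\xi$ gives generic branches $b|\zeta$.

Stage $0$ is trivial: $T^0$ has one empty node on each level, and $D_0$ is as large as possible.

*Case 1: $\xi=\zeta+1$.* A bookkeeping function gives, in $W[g_\zeta]$, a $T^\zeta\times\mathbb B$-name $\dot R_\xi$ for a $\kappa$-Aronszajn tree with levels $\{\alpha\}\times\mu$. Stage $\xi$ consists of three steps.

- Force with $\mathrm{Col}(\kappa,\theta_\zeta)$, where $\kappa+\xi\le\theta_\zeta<\lambda$ is chosen in Theorem 3.
- Force with ${}^{<\kappa}\kappa$.
- Add a fast club $C_\xi$. Conditions are pairs $(e,E)$ with $e$ closed bounded and $E$ club in $\kappa$. An extension shrinks $E$ and end-extends $e$ by points of $E$.

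So $C_\xi$ is almost contained in every club of the preceding model. Let $L=L_\xi$ be the set of its points of cofinality $\mu$.

After forcing with $T^\zeta$, the algebra $\mathbb B$ is still complete and $\mu$-c.c. There put
$$z_{\alpha,i}(\beta)=\{k:[\![(\beta,k)<(\alpha,i)]\!]\ne0\}\in[\mu]^{<\mu}\qquad(\beta<\alpha).$$
For $t\in T^\zeta_\alpha$ let $\mathcal Z(t)$ be the set of functions that some node above $t$ forces to be one of the $z_{\alpha,i}$. It has size $\le\mu$. If $\beta<\alpha$, each member of $\mathcal Z(t)$ is covered below $\beta$, pointwise, by fewer than $\mu$ members of $\mathcal Z(t{\restriction}\beta)$.

For sequences $u\subseteq u'$ of functions from $\mu$ to $\mu$, say that $u'$ *obeys $(Z,\iota)$ above $u$* if
$$u'(\beta)(k)\ge\iota\quad\text{whenever }\beta\in L\cap\mathrm{dom}(u'\setminus u),\ z\in Z,\ k\in z(\beta).$$

By recursion on $\alpha$ we define, for $t\in T^\zeta_\alpha$, a set $U(t)$ of such sequences of length $\alpha$. Begin with the empty sequence. To go from $\alpha\notin L$ to $\alpha+1$, append the zero function. At a limit $\alpha\notin L$, take all sequences whose proper initial segments were admitted along $t$.

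For $\alpha\in L$, let $B_\alpha$ consist of the tuples $(t,u,Z,\iota,v)$ such that

- $t\in T^\zeta_\alpha$, and $u\in U(t{\restriction}\beta)$ for some $\beta\in\alpha\setminus L$;
- $Z\in[\mathcal Z(t)]^{<\mu}$ and $\iota<\mu$;
- $v$ is a partial function from $\mu$ to $\mu$ of size $<\mu$.

An extension keeps $t$ and increases the other coordinates, and its sequence must obey $(Z,\iota)$ above $u$. We call $u$ the *stem*. This poset is $\mu$-closed with infima, has size $\mu$, and lies in $W$.

Let $\delta$ be the least Cohen step $\ge\min(C_\xi\setminus(\alpha+1))$ such that $W_\delta$ contains an enumeration of $B_\alpha$ in type $\mu$. Fix one, and read $B_\alpha$ at $\delta$ from every start. A start with first coordinate $t$ yields a sequence $u^*$ of length $\alpha$ and a total function $v^*$. Put $u^*$ in $U(t)$, and put $u^{*\frown}v^*$ in $U(t')$ for each immediate successor $t'$ of $t$. That $u^*$ has length $\alpha$ follows from the next fact below $\alpha$.

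**2.1 Fact.** If $t\in T^\zeta_\alpha$, $\beta\in\alpha\setminus L$, $u\in U(t{\restriction}\beta)$, $Z\in[\mathcal Z(t)]^{<\mu}$ and $\iota<\mu$, then some member of $U(t)$ extends $u$ and obeys $(Z,\iota)$ above $u$.

**Proof.** Induct on $\alpha$, using the covering property to pass to lower levels. If $\alpha\in L$, start from $(t,u,Z,\iota,\emptyset)$. If $\alpha=\gamma+1$ with $\gamma\in L$, use a start in $B_\gamma$ whose set covers $Z$ below $\gamma$ and whose $v$ is constantly $\iota$ on $\bigcup_{z\in Z}z(\gamma)$. In the other cases append zeros or take unions of length $<\mu$. ⊣

Let $a^\xi_\alpha=a^\zeta_\alpha\cup\{\zeta\}$ and $D_\xi=D_\zeta$. A node of $T^\xi$ is a node $t$ of $T^\zeta$ together with a member of $U(t)$ as row $\zeta$. Demands (i)–(iv) follow from 2.1.

*Limit stages.* If $\mathrm{cf}^W\xi\ge\kappa$, stage $\xi$ is $\mathrm{Col}(\kappa,\xi)$. In all cases $|\xi|\le\kappa$ now. Fix the sets $a^\xi_\alpha$, and a continuous cofinal sequence $\langle\xi_i:i<\mathrm{cf}\,\xi\rangle$ starting at $0$. Let $D^0_\xi$ consist of the limit $\beta>\mu$ of cofinality $<\mu$ such that

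- (iii) holds at $\beta$;
- $\xi_i\in a^\xi_\beta$ for $i<\min(\beta,\mathrm{cf}\,\xi)$;
- $a^\xi_\beta\subseteq\xi_\beta$, if $\mathrm{cf}\,\xi=\kappa$.

*Case 2: $\mathrm{cf}\,\xi\neq\mu$.* There is no further forcing. Let $D_\xi=D^0_\xi$. For $\beta\in D_\xi$ take all $y$ such that $y|\zeta\in T^\zeta_\beta$ for every $\zeta\in a^\xi_\beta$. Other levels are obtained by restriction. A node is determined by fewer than $\mu$ of its restrictions, so levels have size $\le\mu$.

For (iv), lift $t$ along a closed set of $\xi_i$'s of order type $<\mu$ that is cofinal in $a^\xi_\beta$. If $\mathrm{cf}\,\xi=\kappa$ and $\zeta<\xi_\alpha$, let this set have $\xi_\alpha$ as a limit point. At successor steps use (iv) for the earlier trees, and at limits take unions.

*Case 3: $\mathrm{cf}\,\xi=\mu$.* Stage $\xi$ adds $D_\xi$ and the corresponding levels by initial segments. A condition is a bounded subset of $D^0_\xi$, closed under suprema of fewer than $\mu$ elements, with levels satisfying (i)–(iv). This forcing is $\kappa$-closed with infima: take the union, and if a top level is required, put all branches on it.

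Any higher $\beta\in D^0_\xi$ can be added to a condition. Consider the triples $(x,\zeta,t)$ where $x$ is an old node or $\emptyset$, $\zeta$ is some $\xi_i$, and $x|\zeta\subseteq t\in T^\zeta_\beta$. Order them by increase of all coordinates. This poset is $\mu$-closed, by (ii) and Case 2. By (iv), we can lengthen $x$ to any higher old level and raise $\zeta$ to any higher $\xi_i$. Through each triple choose a filter meeting these $\mu$ dense sets, and take the union of its third coordinates. These unions form the new level.

This defines the $(\kappa,\lambda)$-collapse $\mathbb F$.

*The poset $\mathbb T$.* Conditions are triples $(\xi,\alpha,x)$ with $\alpha\in D_\xi$ and $x\in T^\xi_\alpha$. Put $(\xi',\alpha',x')\le(\xi,\alpha,x)$ if $\alpha\le\alpha'$, $x\subseteq x'$ and $\xi\in a^{\xi'}_{\alpha'}\cup\{\xi'\}$.

Given a decreasing sequence of length $<\mu$, the union of its nodes restricts to a node of each tree involved, by (ii). Lifting these restrictions to a high level as in Case 2 gives a lower bound.

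By (iv), the first coordinate of a condition can be raised arbitrarily. So (v) makes $\mathbb T$ $\kappa$-c.c. Given $\mu$ maximal antichains, take $\xi$ above all their first coordinates. Each antichain induces a dense open subset of $T^\xi$, and a high enough level lies in all of these. So $\mathbb T$ adds no $\mu$-sequences, and therefore $\mathbb T\times\mathbb B$ is $\kappa$-c.c.

Consequently each $\kappa$-Aronszajn tree of the final model appears in the extension by $F_\zeta*(T^\zeta\times\mathbb B)$ for some $\zeta<\lambda$. Taking $\mu$ disjoint copies, we may assume its levels are $\{\alpha\}\times\mu$. Mixing with a special tree from $W$, we may assume its name is forced to be Aronszajn. So the bookkeeping can arrange that it is some $R_\xi$.

**2.2 Claim.** Each $R_\xi$ is special in the final model.

**Proof.** Let $u$ be row $\xi-1$ of the generic branch. Colour $(\beta,k)$ by $u(\beta)(k)$ for $\beta\in L$. By genericity of the readings, the colours below any node with level in $L\cap\mathrm{acc}\,L$ tend to $\mu$. Colour a node with level in $\mathrm{acc}\,L\setminus L$ by the lower limit of the colours of its predecessors with levels in $L$. This is less than $\mu$, because the level has cofinality $<\mu$.

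The extended colouring still tends to $\mu$ below nodes with level in $L\cap\mathrm{acc}\,L$. So no node has $\mu$ predecessors of one colour, and each colour class is a union of $\mu$ antichains. Thus $R_\xi$ is special on a club of levels.

Above a node on such a level there are at most $\mu$ nodes before the next such level. Number them by ordinals below $\mu$, and pair each number with the antichain of the base node. Together with the $\mu$ nodes below the club, this specializes $R_\xi$. ⊣

Theorem 2 now follows from the next theorem.

**3. Theorem.** The cardinals $\theta_\zeta$ can be chosen so that (v) holds at every stage.

**Proof.** Let $j$ witness $\kappa\to\lambda$. Then $j(\mathbb L)$ is a $(\mu,\lambda)$-collapse extending $\mathbb L$, and we use $W_\eta$ for all $\eta\le\lambda$. Let $\mathbb R_\eta\in W$ be the iteration leading from $W$ to $W_\eta$. In $W_\lambda$, $j$ lifts to $W$, and the target model is closed under $\mu$-sequences. Stars denote the $j$-image of the construction. The starred iteration is $\lambda$-closed.

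Call $\xi>0$ *principal* unless it is a limit of cofinality $<\mu$. Along with the construction we choose, in $W$, an ordinal $\eta_\xi\in[\kappa,\lambda)$ and $\mathbb R_\lambda$-names for the following objects.

(A) A family $\mathcal H_\xi$ of at most $\mu$ filters on $F_\xi$, each generic over $W$, whose restrictions lie in the earlier families. If $\zeta<\xi$, $f\in F_\xi$ and $f|\zeta\in h\in\mathcal H_\zeta$, then some member of $\mathcal H_\xi$ extends $h$ and contains $f$.

(B) For $h\in\mathcal H_\xi$, a condition $q(h)\in F^*_{j(\xi)}$ below $j[h]$ and below every $q(h|\zeta)$. It decides level $\kappa$ of $T^{*j(\xi)}$ to be a set $Y(h)$.

We identify row $\zeta$ with row $j(\zeta)$. Then $q(h)$ forces that $T^{*j(\xi)}$ below level $\kappa$ is the tree $T^\xi$ of $W[h]$. So $Y(h)$ consists of cofinal branches of that tree, and $y|\zeta\in Y(h|\zeta)$ for $y\in Y(h)$.

For principal $\xi$ we use two Cohen steps $\pi_\xi<\tau_\xi$ above all earlier $\eta_\zeta$. They are chosen late enough for the readings below to make sense. By the $\lambda$-c.c., they can be chosen in $W$.

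*The filters.* $\mathcal H_0$ is trivial. For principal $\xi$, let $A_\xi$ consist of the triples $(f,\zeta,h)$ as in (A). An extension strengthens $f$, raises $\zeta$ and extends $h$. This poset is $\mu$-closed with infima.

Read $A_\xi$ at $\pi_\xi$ from every start, and let $\mathcal H_\xi$ consist of the filters generated by the first coordinates. In any triple, $\zeta$ can be raised by (A) below $\xi$, and $f$ can be extended into any dense set of $W$ because $h$ is generic. So (A) holds.

For non-principal $\xi>0$, take all filters $\{f:\forall\zeta<\xi\ f|\zeta\in h_\zeta\}$ given by coherent sequences $h_\zeta\in\mathcal H_\zeta$. Their genericity is proved in 3.1.

*The conditions.* Begin with a lower bound for the $q(h|\zeta)$. If $\xi$ is not principal, strengthen it to decide $Y(h)$.

If $\xi$ is a successor, use the unions of the images of $h$ at the first two steps of stage $j(\xi)$. At the third use $(C_\xi\cup\{\kappa,\tau\},\dot E)$, where $\dot E$ names the intersection of the images of the clubs occurring in $h$.

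One arbitrarily large $\tau$ serves for all $h$. Indeed, by $\lambda$-closure a club of ordinals can each be forced into $\dot E$, and the intersection of these $\mu$ clubs contains a club of $W$.

Now $\kappa\in L^*$. The poset $B(h)=B^*_\kappa$ does not depend on $\tau$. So, for large $\tau$, all the $B(h)$ are read at the first Cohen step $\tau_\xi\ge\tau$. Strengthen the condition to decide the enumeration used, and hence $Y(h)$.

If $\xi$ is a principal limit, then $\xi'=\sup j[\xi]$ has cofinality $\mu$ in $W_\lambda$. Strengthen the condition below $\xi'$ to decide some $\beta\in D^{*0}_{\xi'}$ above $\kappa$ with $j[\xi]\subseteq a^{*\xi'}_\beta$, and to decide level $\beta$ of the trees indexed by $a^{*\xi'}_\beta$. Let $B(h)$ consist of the triples $(x,\zeta,t)$ such that

- $x\in T^\xi$ has level in $D_\xi\cup\{0\}$;
- $\zeta<\xi$ and $x|\zeta\subseteq t\in T^{*j(\zeta)}_\beta$.

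Order them as in Case 3. This poset is $\mu$-closed with infima. By (iv) we can lengthen $x$, and once $x$ is long enough we can raise $\zeta$ to any given ordinal below $\xi$. Reading $B(h)$ at $\tau_\xi$ from every start therefore gives a level $\beta$ for stage $\xi'$, as in Case 3.

If $\mathrm{cf}^W\xi=\mu$, then $\xi'=j(\xi)$, and we put this level on top of those given by $h$. Otherwise $\xi'<j(\xi)$ is outside the support of every $j(f)$. Then we make this the first level at stage $\xi'$, and put the union of the images of $h$ at stage $j(\xi)$.

Thus, for every principal $\xi$, each member of $Y(h)$ comes from a reading of $B(h)$ at $\tau_\xi$.

*Traces.* Once (v) is known at $\xi$, strengthen $q(h)$ to decide the sets $\mathcal Z^*(y)$ for $j(\dot R_{\xi+1})$ and $y\in Y(h)$. A *trace* is a function $p:\kappa\times\mu\to\mathbb B$, with fewer than $\mu$ nonzero values on each level, such that
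$$p(\beta,k)=\bigvee_{i<\mu}\big(p(\alpha,i)\wedge[\![(\beta,k)<(\alpha,i)]\!]\big)\qquad(\beta<\alpha).\tag{$*$}$$
Here the Boolean values are those of $\dot R_{\xi+1}$ in $W[h][y]$. The *support* of $p$ is the function $\beta\mapsto\{k:p(\beta,k)\neq0\}$.

Every member of $\mathcal Z^*(y)$ is the support of a trace. To see this, note that $j[\mathbb B]$ is a complete subalgebra of $j(\mathbb B)$, by the $\mu$-c.c. Extend a witnessing node so that it decides the values $[\![(\beta,k)<(\kappa,i)]\!]$, and project these values to $j[\mathbb B]$. Choose a trace for each member.

Take $\eta_\xi$ above all the steps and all the $\eta_\zeta$ used so far, with $\mathcal H_\xi$, the maps $B$ and $Y$, and the traces in $W_{\eta_\xi}$. The cardinal $\theta_\xi$ is chosen after 3.2.

Assume now that everything has been done below $\rho$, including (v). We prove (v) at $\rho$. No traces are needed at $\rho$ itself.

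*Frames.* A *frame of length $\nu\le\rho$* is an object of $W$ consisting of:

- a condition $c\in\mathbb R_{\eta_\nu}$;
- a closed set $J\subseteq\nu+1$ of size $<\mu$, containing $0$, $\nu$ and the predecessor of each successor member, and cofinal in each non-principal member;
- for each principal $\zeta\in J$, a condition $f_\zeta\in F_\zeta$ and an $\mathbb R_{\pi_\zeta}$-name $\dot r_\zeta$.

A principal $\zeta\in J$ has an immediate predecessor $\zeta^-$ in $J$. We require $c$ to force that $\dot r_\zeta$ is a reading of $A_\zeta$ at $\pi_\zeta$, that the resulting filter $\dot h_\zeta$ is in $\mathcal H_\zeta$, and that
$$\dot r_\zeta[c]=(f_\zeta,\zeta^-,\dot h_{\zeta^-}).$$
At limit points $\zeta$ of $J$, $\dot h_\zeta$ names the filter determined by the earlier ones.

**3.1 Lemma.**

(1) Given a frame and $f\in F_\nu$ with $f|\zeta\le f_\zeta$ for all principal $\zeta\in J$, some extension of $c$ forces $f\in\dot h_\nu$.

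(2) If $c_0$ forces $f'\in\dot h\in\mathcal H_\nu$, there are a frame with $c\le c_0$ forcing $\dot h_\nu=\dot h$, and an $f\le f'$ with $f|\zeta=f_\zeta$ for all principal $\zeta\in J$.

**Proof.** (1) At each $\pi_\zeta$ push $(f|\zeta,\zeta^-,\dot h_{\zeta^-})$. By induction along $J$, the result forces $f|\zeta\in\dot h_\zeta$.

(2) Choose elementary submodels $K_n\in K_{n+1}$ of a large $H(\chi)^W$, of size $<\mu$, containing the data, with $K_n\cap\mu\in\mu$. Choose $c_{n+1}\le c_n$ in $K_{n+1}$, lying in every dense open set of $K_n$. Let $K=\bigcup K_n$, let $c=\inf c_n$, and let $J$ be the closure of $K\cap(\nu+1)$.

Each principal $\zeta\in J$ is in $K$, so $c$ decides a name for a reading that gives $\dot h|\zeta$. The sequence $c(\pi_\zeta)$ has length $K\cap\mu$. Along its proper initial segments, $c$ decides the first two coordinates of the reading, as members of $K$. The second coordinates are cofinal in $K\cap\zeta$. The first are coinitial among the members of $K$ that $c$ forces into $\dot h|\zeta$.

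Taking infima gives the required equation. The $f_\zeta$ cohere because infima commute with restriction. ⊣

Apply (2), extend $f$ into a given dense set, and apply (1). This proves the genericity left open in (A). That argument uses only the filters, and works with any sufficiently large $\eta_\nu$.

*States.* Let $g$ be any $W$-generic filter on $F_\rho$. For a frame $s$ whose $f_\zeta$ all lie in $g$, write $s\Vdash\varphi$ if, for some $f\in g_\nu$, the condition $c$ forces "$f\in\dot h_\nu$ implies $\varphi$". This relation is closed under conjunctions of fewer than $\mu$ statements. By 3.1(1) it is consistent. Any statement about members of $W$ that holds in $W[g_\nu]$ is forced by $s$ to hold in $W[\dot h_\nu]$.

A *state* is such a frame with further data for each principal $\zeta\in J$. These are a *stem* $x_\zeta\in W$ and an $\mathbb R_{\tau_\zeta}$-name $\dot r'_\zeta$. The condition $c$ must force that $\dot r'_\zeta$ is a reading of $B(\dot h_\zeta)$ at $\tau_\zeta$ giving a branch $\dot y_\zeta\in Y(\dot h_\zeta)$. At limit points of $J$, $\dot y_\zeta$ names the union of the earlier branches. Write $s|\zeta$ for the restriction to $\eta_\zeta$ and $J\cap(\zeta+1)$. We require:

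- For a principal limit $\zeta$,
$$s|\zeta\Vdash\dot r'_\zeta[c]=(x_\zeta,\zeta^-,t)\text{ for some }t\supseteq\dot y_{\zeta^-}.$$
- For a successor $\zeta$, the state also specifies $\iota_\zeta<\mu$ and a set $P_\zeta$ of fewer than $\mu$ many $\mathbb R_{\eta_{\zeta^-}}$-names, which $s|\zeta^-$ forces to be traces, and
$$s|\zeta\Vdash\dot r'_\zeta[c]=(\dot y_{\zeta^-},x_\zeta,\{\mathrm{supp}\,\dot p:\dot p\in P_\zeta\},\iota_\zeta,v)\text{ for some }v.$$

An extension strengthens $c$ and the $f_\zeta$, increases $J,x_\zeta,P_\zeta,\iota_\zeta$, and keeps the names of the readings.

A decreasing sequence of fewer than $\mu$ states has a *limit*, obtained by taking infima, unions and the closure of the index set. Limits commute with restriction. If $w\le s|\zeta$, replacing $s|\zeta$ by $w$ gives a state $w^\frown s\le s$.

**3.2 Lemma.** Let $s$ be a state of length $\nu$.

(1) The stem $x_\zeta$ can be lengthened to $x$, changing nothing else but $c(\tau_\zeta)$, in each of the following cases.

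- $\zeta$ is a limit, $x\in T^\zeta$ has level in $D_\zeta$, and $s|\zeta^-\Vdash x|\zeta^-\subseteq\dot y_{\zeta^-}$.
- $\zeta$ is a successor, $x\in U(t)$ has length outside $L_\zeta$, and $s|\zeta$ forces that $t\subseteq\dot y_{\zeta^-}$ and that $x$ obeys $(\{\mathrm{supp}\,\dot p:\dot p\in P_\zeta\},\iota_\zeta)$ above $x_\zeta$.

(2) If $D\in W$ is dense open in $\mathbb R_{\eta_\nu}$ and $\alpha<\kappa$, some extension of $s$ has its condition in $D$ and all its stems of height $>\alpha$.

**Proof.** (1) Push the result of replacing $x_\zeta$ by $x$ in $\dot r'_\zeta[c]$.

(2) Take $f_0\in g_\nu$ below all the $f_\zeta$ and all witnesses to the requirements on $s$. Given $f'\le f_0$, use 3.1(1) to find $c_0\le c$ in $D$ forcing $f'\in\dot h_\nu$. Repeat the proof of 3.1(2) with $s,\alpha\in K$, keeping the names occurring in $s$.

The resulting condition also decides names for readings of the branches $\dot y_\nu|\zeta$, for principal $\zeta\in K$. Along proper initial segments at $\tau_\zeta$ it decides their stems and ordinal coordinates, and names for traces with the required supports. Taking infima, all requirements on a state are forced outright, and the stems have height $>\alpha$.

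So we obtain $f\le f'$ and a tuple that is the desired extension whenever $f\in g$. Such $f$ are dense below $f_0$. ⊣

Using canonical names, there are fewer than $\lambda$ pairs $(w,P)\in W$ where $w$ could be a state of length $\xi$ and $P$ could be its set $P_{\xi+1}$. **We take $\theta_\xi$ at least as large as their number.** This choice uses only objects defined before the forcing at stage $\xi+1$.

*Good states.* For a successor $\zeta\le\rho$, let $W^\zeta$ be the model just before $C_\zeta$ is added. There fix an enumeration in type $\kappa$ of the pairs $(w,P)$ with $w$ of length $\zeta-1$. The position of a pair is its *index*.

By (v) at $\zeta-1$, there is a club $E_\zeta\in W^\zeta$ of ordinals $\gamma>\mu$ for which $T^{\zeta-1}$ forces:

> Every ordinal below $\kappa$ that is definable in $H(\chi)$ from the parameters and ordinals below $\gamma$ is itself below $\gamma$.

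The parameters are the construction so far, including $\mathbb B$ and $\dot R_\zeta$, the generic objects of this model, the enumerations, the earlier clubs $E_{\zeta'}$, and a well-ordering of $H(\lambda)^W$ in $W$. "Least" refers to that well-ordering. Names for the enumerations and clubs are chosen recursively in $W$.

For a state $s$ and a successor $\zeta\in J$, put $\gamma_\zeta(s)=\min(L_\zeta\setminus\mathrm{dom}\,x_\zeta)$. Let $b$ be a generic branch of $T^\nu$. A state $s$ of length $\nu$ is *good* if all its stems agree with $b$ (a successor stem $x_\zeta$ being part of row $\zeta-1$), and for every successor $\zeta\in J$,
$$C_\zeta\setminus\mathrm{dom}\,x_\zeta\subseteq E_\zeta\quad\text{and}\quad\mathrm{index}(s|\zeta^-,P_\zeta)<\gamma_\zeta(s).$$

The choice of $E_\zeta$ gives the following rule.

$(**)$ The demand on the index at $\zeta$ survives if $s|\zeta^-$ is replaced by a state definable from $s|\zeta^-$, $P_\zeta$, the parameters and ordinals below $\gamma_\zeta(s)$.

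Members of a definable set of size $\le\mu$ in $W$ may also be used in such definitions. In particular, so may sequences of length $<\mu$ that are bounded in $\gamma_\zeta(s)$.

**3.3 Fact.** Every state of length $\nu$ has an extension $s'$ for which there is a node $x\in T^\nu$, of arbitrarily high level, such that $s'\Vdash x\subseteq\dot y_\nu$ and $x$ forces that $s'$ is good.

**Proof.** By 3.2(2), choose decreasing states $s_n$ and increasing $\alpha_n\in D_\nu$ as follows. The rectangle $a^\nu_{\alpha_n}\times\alpha_n$ contains the domains of the stems of $s_n$. The ordinal $\alpha_n$ exceeds the indices occurring in $s_n$, and bounds $C_\zeta\setminus E_\zeta$ for successor $\zeta\in J(s_n)$. The state $s_{n+1}$ decides $\dot y_\nu{\restriction}\alpha_n$ and has stems of height $>\alpha_n$.

Let $s'$ be the limit and $x$ the union of the decided nodes. Each pair $(s'|\zeta^-,P_\zeta)$ is the limit of pairs with indices below $\sup\alpha_n<\gamma_\zeta(s')$. So its index is below $\gamma_\zeta(s')$. ⊣

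Say that $s$ *passes* $\alpha$ if $\gamma_\zeta(s)>\alpha$ for all successor $\zeta\in J$.

**3.4 Lemma.** For $\nu\le\rho$, the following hold in $W[g_\nu][b]$ for states of length $\nu$.

(1) The limit of a decreasing sequence of fewer than $\mu$ good states is good.

(2) For each $\alpha<\kappa$, every good state has a good extension that passes $\alpha$.

(3) For each node $x\subseteq b$, every good state has a good extension that forces $x\subseteq\dot y_\nu$.

(4) For each dense open $D\subseteq\mathbb R_{\eta_\nu}$ in $W$, every good state has a good extension with its condition in $D$.

**Proof.** Induct on $\nu$.

(1) For the limit $s$, the ordinal $\gamma_\zeta(s)$ exceeds all the indices at $\zeta$ along the sequence. It has cofinality $\mu$, so they are bounded in it. The limit pair is definable from them.

(2) implies (3). Choose decreasing good states $s_n$ and increasing $\alpha_n\in D_\nu$ above the level of $x$, so that $J(s_n)\cap\nu\subseteq a^\nu_{\alpha_n}$ and $s_{n+1}$ passes $\alpha_n$. The limit passes $\alpha=\sup\alpha_n$. Its successor stems therefore determine their rows below $\alpha$, since a row is zero off the corresponding $L_\zeta$.

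Going up along $J$, use 3.2(1) to lengthen each limit stem of height $<\alpha$ to $(b{\restriction}\alpha)|\zeta$. Inductively, the restriction to $\zeta$ forces $(b{\restriction}\alpha)|\zeta\subseteq\dot y_\zeta$. The resulting state is good by $(**)$.

(3) implies (4). Let $x$ force that $s$ is good. By (3), some state below $s$ forces $x\subseteq\dot y_\nu$. Extend it into $D$ by 3.2(2), and apply 3.3. The node obtained extends $x$ and forces the desired conclusion.

It remains to prove (2), which we do by induction on $\alpha$. If $\mathrm{cf}\,\alpha\neq\mu$, then (1) gives an extension passing all smaller ordinals. This extension passes $\alpha$, since $\alpha$ lies in no $L_\zeta$.

So let $\mathrm{cf}\,\alpha=\mu$. Suppose that the set $\Sigma$ of good extensions of some good state contains no state passing $\alpha$.

**3.5 Claim.** If $s\in\Sigma$ and $\zeta\in J(s)$ is a successor, then $\gamma_\zeta(s)\le\alpha$ and $\alpha\in L_\zeta$.

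**Proof.** By the choice of the clubs, $\gamma_\zeta(s)$ increases with $\zeta$. Suppose $\gamma_\zeta(s)>\alpha$, and let $w$ be the least good extension of $s|\zeta^-$ that passes $\alpha$. Then $w^\frown s$ is good by $(**)$, and it passes $\alpha$. This is impossible.

Since $s$ has extensions in $\Sigma$ passing any $\alpha'<\alpha$, the set $L_\zeta$ meets every interval $(\alpha',\alpha]$. Hence $\alpha\in L_\zeta$. ⊣

By (3) and (4) at $\zeta^-$, the values of a name $\dot p\in P_\zeta$ can be decided by good states. Values decided by one good state obey $(*)$, with the Boolean values computed from $b$.

**3.6 Claim.** Let $s\in\Sigma$, let $\zeta\in J(s)$ be a successor, let $\dot p\in P_\zeta$ and let $i<\mu$. There is $s'\le s$ in $\Sigma$ such that no good extension of $s'|\zeta^-$ forces $\dot p(\alpha,i)\neq0$.

**Proof.** Let $\Gamma$ be $\mathbb B$-generic over $W[g_{\zeta^-}][b|\zeta^-]$. Let $N$ be the set of nodes $(\beta,k)$ such that every value of $\dot p(\beta,k)$ forced by a good extension of $s|\zeta^-$ lies in $\Gamma$.

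The levels of $N$ have size $<\mu$, and $N$ is downward closed by $(*)$. As $R_\zeta$ is Aronszajn, Kurepa's lemma shows that $N$ is bounded. Let $\beta$ be least such that $\mathbb B$ forces level $\beta$ of $N$ to be empty. By definability, $\beta<\gamma_\zeta(s)\le\alpha$.

For each $k<\mu$ there are then a maximal antichain $\{d_{k,l}\}_l$ of $\mathbb B$ and good states $w_{k,l}\le s|\zeta^-$ forcing $\dot p(\beta,k)\wedge d_{k,l}=0$. Take the least such system. By $(**)$, each $w_{k,l}{}^\frown s$ is in $\Sigma$.

Given $d\neq0$, choose $k,l$ such that
$$d'=d\wedge d_{k,l}\wedge[\![(\beta,k)<(\alpha,i)]\!]\neq0.$$
By $(*)$, any value of $\dot p(\alpha,i)$ forced by a good extension of $w_{k,l}$ is disjoint from $d'$.

Repeat the argument below $w_{k,l}{}^\frown s$, with $d$ the complement of the join of the elements $d'$ found so far. Use (1) at limits. By the $\mu$-c.c., these elements form a maximal antichain after fewer than $\mu$ steps. ⊣

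*Runs.* Given $s\in\Sigma$, we try to build good states $w_\zeta\le s|\zeta$ that pass $\alpha$, by recursion on $\zeta\in J(s)$. Each is to restrict to an extension of the earlier ones.

Let $w_0=s|0$. At a principal limit, let $w_\zeta=w_{\zeta^-}{}^\frown(s|\zeta)$. At a limit point of $J(s)$, take the limit of the states $w_{\zeta'}{}^\frown(s|\zeta)$. It is good by (1) applied to its restrictions.

At a successor $\zeta$, let $w^+$ be the least good extension of $w_{\zeta^-}$ that

- passes $\alpha$;
- decides $\dot p(\alpha,\cdot)$ for all $\dot p\in P_\zeta$;
- forces $x\subseteq\dot y_{\zeta^-}$ for a node $x\subseteq b|\zeta^-$ of level $>\alpha$ which decides the Boolean values of $\dot R_\zeta$ on levels $\le\alpha$.

Let $I$ be the set of $i$ for which one of the decided values $\dot p(\alpha,i)$ is nonzero. Let $Z=\{z_{\alpha,i}:i\in I\}$, and let $u$ be row $\zeta-1$ of $b$. The step *succeeds* if
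$$u{\restriction}\alpha\text{ obeys }(Z,\iota_\zeta)\text{ above }x_\zeta,\quad\text{and}\quad u(\alpha)(i)\ge\iota_\zeta\text{ for }i\in I.$$

In that case $(*)$ and 3.2(1) let us lengthen the last stem of $w^{+\frown}(s|\zeta)$ to $u{\restriction}(\alpha+1)$. Call the result $w_\zeta$. It passes $\alpha$. It is good because $w^+$ is definable from $s|\zeta^-$, $P_\zeta$ and $\alpha$.

If every step succeeds, then $w_\nu\in\Sigma$ passes $\alpha$, which is impossible. We will force a run to succeed.

For a successor $\zeta$ occurring in $\Sigma$, the sequence $u{\restriction}(\alpha+1)$ was produced in Case 1 by some reading $r^\zeta$ of $B_\alpha$, at a step
$$\delta_\zeta\ge\gamma:=\min(C_\zeta\setminus(\alpha+1))\in E_\zeta.$$

Define a function $\Phi_\zeta$ on ${}^\omega\alpha$ as follows. Given the indices of a decreasing sequence of pairs $(w,P)$, form their limit, carry out the run up to $\zeta$, and return $(I,Z)$. If this is impossible, return $(\emptyset,\emptyset)$.

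This function is definable from $\alpha$ and the parameters in $W^\zeta[b|\zeta^-]$. It is coded by a subset of $\mu$, so it belongs to $W_\eta$ for some $\eta<\kappa$. The least such $\eta$ is below $\gamma$. Thus
$$\Phi_\zeta\in W_{\delta_\zeta}.$$
Likewise, by definability, $\delta_{\zeta'}<\gamma\le\delta_\zeta$ for successors $\zeta'<\zeta$ in the same state of $\Sigma$.

Now return to $V$. Let $(c_0,\dot e_0)\in\mathbb L*(F_\nu*T^\nu)$ force the situation described. This forcing is $\mu$-closed when we use nodes with levels in $D_\nu$. We choose decreasing conditions $(c_n,\dot e_n)$ and names $\dot s_n$ for decreasing members of $\Sigma$.

Let $(c_{n+1},\dot e_{n+1})$ decide $J(\dot s_n)$ and, for each successor $\zeta$ in it:

- the ordinal $\iota_\zeta$ of $\dot s_n$ and the index of $(\dot s_n|\zeta^-,P_\zeta)$;
- $\delta_\zeta$, and $\mathbb L_{\delta_\zeta}$-names for $r^\zeta$ and $\Phi_\zeta$, which are kept once chosen;
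- the length of the stem of $r^\zeta[c_n]$ and the domain of its last coordinate.

To get $\dot s_{n+1}$, apply 3.6 for all these $\zeta$, all $\dot p\in P_\zeta$ and all $i$ in the corresponding domain. Then extend further to pass an ordinal below $\alpha$ that bounds all these lengths.

Let $c=\inf c_n$, let $\dot e$ name a lower bound of the $\dot e_n$, and let $\dot s$ name the limit state. For each successor $\zeta\in J(\dot s)$, the sequence of decided indices and the final $\iota_\zeta$ lie in $V$. Applying the name of $\Phi_\zeta$ to that sequence gives an $\mathbb L_{\delta_\zeta}$-name $(\dot I,\dot Z)$.

Write $r^\zeta[c]=(t,u_0,Z_0,\iota_0,v)$. Our choices ensure that $u_0$ has length at most $\gamma_\zeta(\dot s)$, and that $\dot I$ is disjoint from $\mathrm{dom}\,v$. At $\delta_\zeta$ push
$$\big(t,\ u_0,\ Z_0\cup\dot Z,\ \max(\iota_0,\iota_\zeta),\ v\cup(\dot I\times\{\iota_\zeta\})\big).$$

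The steps $\delta_\zeta$ are distinct and fewer than $\mu$ in number, so all these pushes together give a condition $c'\le c$. By induction on $\zeta$, $(c',\dot e)$ forces that every step of the run of $\dot s$ succeeds. This contradiction proves 3.4. ⊣

**3.7 Claim.** If $h\in\mathcal H_\rho$, then every $y\in Y(h)$ is $T^\rho$-generic over $W[h]$.

**Proof.** Otherwise some condition of $\mathbb R_{\eta_\rho}$ forces that $\dot y\in Y(\dot h)$ misses $\dot O^{\dot h}$, where $\dot O\in W$ names a dense open subset of $T^\rho$. The proof of 3.2(2) gives $f\in F_\rho$ and a tuple which, for every generic $g\ni f$, is a state forcing that $\dot y_\rho$ misses $\dot O^{\dot h_\rho}$.

Fix such a $g$. By 3.3, some node forces an extension of this state to be good. Extend that node to $x\in\dot O^g$, and take a generic branch through $x$. By 3.4(3), a further state forces $x\subseteq\dot y_\rho$. It also forces $x\in\dot O^{\dot h_\rho}$, contradicting the consistency of $\Vdash$. ⊣

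Finally, let $f\in F_\rho$ force that $\dot A$ is a maximal antichain of $T^\rho$. Choose $h\in\mathcal H_\rho$ containing $f$. By 3.7, the condition $q(h)\le j(f)$ forces that every node on level $\kappa$ extends a member of $j(\dot A)$. So it forces $j(\dot A)$ to be bounded. By elementarity, some extension of $f$ forces $\dot A$ to be bounded. This proves (v), and with it Theorems 3 and 2. ⊣

**4. Theorem.** Suppose that $\kappa_0$ is regular and uncountable, and that $\kappa_0<\kappa_1\to\kappa_2\to\kappa_3\to\cdots$. *Then* there is a $\kappa_0$-closed forcing after which $\kappa_0^{<\kappa_0}=\kappa_0$ and, for every $n$, $2^{\kappa_n}=\kappa_n^+=\kappa_{n+1}$ and all $\kappa_{n+1}$-Aronszajn trees are special.

**Proof.** Let $\mathbb F^0$ be a $(\kappa_0,\kappa_1)$-collapse. For $n\ge1$, apply Theorem 2 with
$$(\mu,\kappa,\lambda)=(\kappa_{n-1},\kappa_n,\kappa_{n+1}),\qquad\mathbb L=\mathbb F^{n-1},$$
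and with $\mathbb B$ the completion of $\mathbb T^1\times\dots\times\mathbb T^{n-1}$. The forcing preceding $\mathbb L$ has size $<\kappa_n$, so $\kappa_n\to\kappa_{n+1}$ still holds. We obtain $\mathbb F^n$ and $\mathbb T^n$. The product $\mathbb T^1\times\dots\times\mathbb T^n$ is $\kappa_n$-c.c. and has size $\kappa_{n+1}$, so the recursion continues.

Iterate the $\mathbb F^n$ with full support, and then force with the full product of the $\mathbb T^n$. The whole forcing is $\kappa_0$-closed.

Let $V^{(n)}$ be the extension by $\mathbb F^0*\dots*\mathbb F^n$. In $V^{(n+1)}$, the poset $\mathbb T^{n+1}$ is $\kappa_{n+1}$-c.c. and adds no $\kappa_n$-sequences. The rest of the iteration, followed by $\prod_{m\ge n+2}\mathbb T^m$, is $\kappa_{n+1}$-closed. By Easton's lemma these two forcings together add no $\kappa_n$-sequences. Neither does $\mathbb F^{n+1}$.

Hence, by the chain condition of $\mathbb T^1\times\dots\times\mathbb T^n$, every $\kappa_n$-sequence of ordinals in the final model lies in the extension of $V^{(n)}$ by that product. There $\kappa_n$ is regular and $2^{\kappa_n}=\kappa_n^+=\kappa_{n+1}$. For $n\geq1$, all $\kappa_n$-Aronszajn trees there are special by Theorem 2. ⊣

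**5. Corollary.** If a huge cardinal is consistent, then so is GCH together with "for every regular uncountable $\mu$, all $\mu^+$-Aronszajn trees are special". In particular, GCH is consistent with there being no Souslin tree on any such $\mu^+$.

**Proof.** Let $j:V\to M$ witness that $\Omega$ is huge, and let $\mathcal U$ be the derived normal measure. The relation $\alpha\to\beta$ is witnessed by a sequence of ultrafilters coded in $V_{\beta+1}$ ([K], 24.11). So $M$ computes it correctly for $\beta\le j(\Omega)$.

Thus $\{\alpha:\alpha\to\Omega\}\in\mathcal U$, and for each such $\alpha$ we have $\{\beta:\alpha\to\beta\}\in\mathcal U$. A diagonal intersection gives an unbounded $X\subseteq\Omega$ such that $\alpha\to\beta$ for all $\alpha<\beta$ in $X$.

Iterate the forcing of Theorem 4 for $\Omega$ steps. At the first step let $\kappa_0=\aleph_1$. At a later step let $\sigma$ be the supremum of the cardinals already used, and let $\kappa_0$ be the least regular cardinal $\ge\sigma$ of the current model. Take $\kappa_1,\kappa_2,\dots$ from $X$, above $\kappa_0$ and above the size of the forcing so far. Take direct limits at inaccessible stages $\gamma$ for which all earlier posets are in $V_\gamma$, and inverse limits elsewhere.

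Each tail is closed at its own $\kappa_0$, so it preserves what has been achieved. The iteration is $\Omega$-c.c., and $\Omega$ stays inaccessible. Every regular uncountable cardinal below $\Omega$ in the extension is some $\kappa_n$ of some step. The equations $\kappa_0^{<\kappa_0}=\kappa_0$ give GCH at $\omega$ and at the singular cardinals. So $V_\Omega$ of the extension is the required model. ⊣

**6. Remark.** Corollary 5 answers Problem 7(1) of [KS] negatively for all $\mu$ at once. Some large cardinal is necessary: by [R2], GCH with no $\aleph_2$-Souslin tree already makes $\aleph_2$ weakly compact in $L$. We do not claim that hugeness is the right assumption.

**7. Problem.** (1) What is the consistency strength of GCH with no Souslin trees on $\aleph_2$ and $\aleph_3$?

(2) Can Souslin trees also be excluded on $\aleph_1$ and on the successors of singular cardinals in Corollary 5?

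(3) Problem 7(2) of [KS], on two stationary sets that do not reflect simultaneously, is not settled here.

**References**

[AG] D. Asperó and M. Golshani, *The special Aronszajn tree property at $\aleph_2$ and GCH*, preprint, arXiv:1809.07638.

[DJ] K. J. Devlin and H. Johnsbråten, **The Souslin Problem**, Lecture Notes in Mathematics 405, 1974.

[G] J. Gregory, *Higher Souslin trees and the generalized continuum hypothesis*, **J. Symbolic Logic** 41 (1976), 663–671.

[GH] M. Golshani and Y. Hayut, *The special Aronszajn tree property*, **J. Math. Logic** 20 (2020), 2050003.

[K] A. Kanamori, **The Higher Infinite**, second edition, Springer, 2003.

[KS] M. Kojman and S. Shelah, *$\mu$-complete Souslin trees on $\mu^+$*, arXiv:math/9306215.

[LS] R. Laver and S. Shelah, *The $\aleph_2$-Souslin hypothesis*, **Trans. Amer. Math. Soc.** 264 (1981), 411–417.

[R1] A. Rinot, *Jensen's diamond principle and its relatives*, **Contemp. Math.** 533 (2011), 125–156.

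[R2] A. Rinot, *Higher Souslin trees and the GCH, revisited*, **Adv. Math.** 311 (2017), 510–531.

[R3] A. Rinot, *Souslin trees at successors of regular cardinals*, arXiv:1812.08743.
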